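\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Claim}{Claim}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbf{Z}}

\begin{document}

\title[Knots of bounded Heegaard genus are rare]{Hyperbolic knots and knots of bounded Heegaard genus are rare}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57M}
\keywords{Heegaard genus, surface bundle, hyperbolic knot, crossing number}

\begin{abstract}
It is known that the proportion of hyperbolic knots among the prime knots with at most $n$ crossings does not tend to one. We show that it tends to zero as $n$ runs through a set of density one. The same holds for the knots with any bounded number of JSJ pieces. In this sense almost every prime knot is a satellite of large Heegaard genus, and almost none has an exterior that is a surface bundle with pseudo-Anosov monodromy. The main step is to show that very few knots have a diagram whose short arcs fall into few homotopy classes.
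\end{abstract}

\maketitle

\section{Introduction}

The \textit{exterior} $X$ of a knot $K \subset S^3$ is the complement of an open regular neighborhood of $K$. The \textit{Heegaard genus} of $K$ is the least genus of a surface that splits $X$ into a handlebody and a compression body. The knot is \textit{fibered} if $X$ is a surface bundle over the circle. The canonical (JSJ) tori cut $X$ into hyperbolic and Seifert fibered manifolds, which we call the \textit{pieces} of $K$. A hyperbolic knot has a single piece.

Small Heegaard genus and fibering occur together in large families. Johnson~\cite{john} described the closed surface bundles of Heegaard genus two: They have fibers of every genus, and they come from Seifert fibered spaces by Dehn surgeries that preserve both structures. One would like to know how much of the world of 3-manifolds such classes account for. Dunfield and Thurston~\cite{dt} proved that fibering is rare in a natural model of the genus two manifolds with torus boundary. They also considered the classical census, the prime knots ordered by crossing number, but there they had only experiments. This census is the subject of the present paper.

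We count knots up to homeomorphism of $S^3$. Let $P(n)$ be the number of prime knots with at most $n$ crossings, and let $P_\tau(n)$ be the number of these that have at most $\tau$ pieces. Our main result is the following.

\begin{Thm}
\label{mainthm}
For each $\tau$ there are constants $C$ and $c$ such that
$$P_\tau(n) \leq C\, n^{-1/14}\, P(n+c)$$
for all $n \geq 3$. Consequently $P_\tau(n)/P(n) \leq C n^{-1/28}$ for all but $O(N/\log N)$ of the integers $n \leq N$.
\end{Thm}

\begin{Coro}
\label{maincoro}
Fix $g$. As $n \to \infty$ through a set of density one, the proportion of prime knots with at most $n$ crossings that lie in any of the following classes tends to zero:

(1) the hyperbolic knots,

(2) the knots whose Heegaard genus, or whose rank of the knot group, is at most $g$,

(3) the fibered knots whose monodromy has at most $g$ canonical reducing curves.
\end{Coro}

Adams~\cite{adams} conjectured that the proportion of hyperbolic knots tends to one. Malyutin~\cite{mal} showed that this conflicts with the additivity of crossing number. Belousov and Malyutin~\cite{bm} then disproved it by showing that the proportion of satellites has positive upper limit. To our knowledge this was the strongest result available, and Corollary~\ref{maincoro} replaces a positive fraction by almost all. For \textit{diagrams}, rather than knots, much is known from Chapman's pattern theorem~\cite{chap}.

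Like these authors, we insert a fixed tangle into a diagram and count the results. The comparison of $P(n+c)$ with $P(n)$ also follows~\cite{mal,bm}. What is new is a proof that a typical knot has many places where the insertion gives \textit{different knots}. The presentations by ideal triangles that we use for this are in the spirit of Delzant and Potyagailo~\cite{dp} and of Agol and Liu~\cite{al}.

Two natural statements are not proved here. We cannot remove the exceptional values of $n$, because no adequate upper bound on $P(n+c)/P(n)$ is known for every $n$. We also do not show that all fibered knots are rare, since the method does not reach those with very many pieces.

The argument has two halves. In Sections~\ref{constrsect} through~\ref{mainsect} we build the tangle, show that an insertion can be undone in boundedly many ways, and deduce Theorem~\ref{mainthm} from two lemmas. Sections~\ref{treesect} through~\ref{symsect} prove these lemmas using the action of the knot group on the tree of pieces.

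\section{Constructing Prime Satellites}
\label{constrsect}

Let $K$ be a nontrivial knot, let $G = \pi_1(X)$ and let $\Pi = \pi_1(\partial X)$.

\begin{Def}
A \textit{cord} is a homotopy class of oriented paths in $X$ whose endpoints are free to move in $\partial X$. Equivalently, it is a double coset $\Pi x \Pi$. The cord $\Pi$ is \textit{trivial}.
\end{Def}

An oriented arc that meets $K$ exactly in its endpoints determines a cord. The group $\Gamma$ of isotopy classes of homeomorphisms of $(S^3,K)$ acts on the set of cords. A \textit{chord} of a diagram of $K$ is an embedded arc that crosses a region of the diagram and has its endpoints in the interiors of edges. A thin ball around a chord meets $K$ in a trivial tangle, which the diagram shows without crossings.

We regard knots and tangles as orbifolds, with cone angle $\pi$ along the strands. By Bonahon and Siebenmann~\cite{bs}, a closed, orientable, irreducible 3-orbifold has a characteristic family of incompressible toric 2-orbifolds, unique up to isotopy. We call the complementary parts \textit{blocks}, to keep them apart from the pieces of $X$. Every suborbifold with incompressible boundary whose interior is hyperbolic of finite volume is isotopic to a block.

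Let $R$ be the tangle made of two parallel strands tied together in a figure-eight knot. It is the union of a figure-eight knot exterior $E$ and an orbifold $R_0$, which is a trivial tangle with a curve around both strands removed. The orbifold $R_0$ has two boundary components and is double covered by the product of a circle and a pair of pants. Hence $R$ is irreducible with incompressible boundary.

Double the regular ideal octahedron along its faces and truncate the cusps. The result is a hyperbolic orbifold $\Omega$. Its underlying space is $S^3$ with balls removed around the six vertices of an octahedral graph, and its singular set is what remains of the edges. Name the vertices $v_0,\dots,v_4,v_\infty$, where $v_0$ is opposite $v_\infty$ and $v_1, v_2, v_3, v_4$ is a cycle. The two paths
$$v_\infty v_1 v_2 v_\infty \qquad \text{and} \qquad v_\infty v_3 v_2 v_0 v_1 v_4 v_0 v_3 v_4 v_\infty$$
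together use each edge once. Glue a copy of $R$ to $\Omega$ at each of $v_0,\dots,v_4$, joining the edges as these paths do. The second path visits $v_0$ twice, and we choose the gluing there so that it runs through the knotted tube twice in the same direction. We obtain a tangle $(B,t)$ with two strands, which is irreducible with incompressible boundary.

If a knot contains $(B,t)$, then it has winding number $\pm 2$ in the solid torus complementary to the copy of $E$ at $v_0$. This does not depend on how the strands are closed up.

Fix a diagram of $(B,t)$ that pairs the four endpoints as the crossingless tangle does, and let $c_0$ be its number of crossings. To \textit{insert} along a chord is to replace the thin ball around the chord by this diagram.

\begin{Lem}
\label{primelem}
Let $K$ be a prime knot that is not a two-bridge knot. Let $e_1,\dots,e_k$ be disjoint chords, with nontrivial cords, in a diagram of $K$ with at most $n$ crossings. Inserting along all of them gives a prime knot $K'$ with at most $n + c_0k$ crossings. The inserted copies of $\Omega$ and $E$ are blocks of $(S^3,K')$.
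\end{Lem}

\begin{proof}
Let $B_i$ be the ball around $e_i$ and let $W$ be the orbifold outside these balls. A sphere in $W$ that misses $K$ bounds a ball that misses $K$, and so misses each $B_i$. A sphere in $W$ that meets $K$ twice bounds a ball with an unknotted arc, since $K$ is prime. This ball contains no $B_i$, because every cord inside it is trivial. Thus $W$ is irreducible.

A compressing disk for $\partial B_i$ would separate the two strands of the tangle outside $B_i$. Neither strand could be knotted, by the argument just given. The tangle would then be rational, and $K$ would be a two-bridge knot. Thus $\partial W$ is incompressible.

So $(S^3,K')$ is a union of irreducible orbifolds along incompressible boundary components. It is therefore irreducible and these components remain incompressible. The lemma follows.
\end{proof}

A \textit{marked knot} $(K;e_1,\dots,e_k)$ is a knot with a list of disjoint oriented arcs attached to it, taken up to homeomorphism of $S^3$.

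\begin{Lem}
\label{undolem}
For each $\tau$ and $m$ there is a constant $C_1$ with the following property. Any knot $K'$ arises from at most $C_1$ marked knots as in Lemma~\ref{primelem} for which $k \leq m$ and $K$ has at most $\tau$ pieces.
\end{Lem}

\begin{proof}
Assume that $K'$ arises from one such marked knot. Call a block of $(S^3,K')$ \textit{wound} if it is a copy of $E$ and $K'$ has winding number $\pm 2$ in its complement. At most $5m$ wound blocks lie in the inserted balls. The others are disjoint copies of $E$ in the exterior $X$ of $K$. Since $K$ and $K'$ agree outside the balls, with the same orientations, $K$ also has winding number $\pm 2$ in the complement of each of these. Their boundaries are therefore essential in $X$, and they are distinct pieces of $K$. Hence there are at most $\tau + 5m$ wound blocks.

Now consider any way of obtaining $K'$. Each inserted copy of $\Omega$ is the hyperbolic block nearest to some wound block, since the two are separated only by $R_0$. So there are at most $\tau + 5m$ candidates for it. To undo the insertion we must choose one of its six boundary components, together with the slope of the rational tangle to be glued in there. By Mostow--Prasad rigidity, a homeomorphism of $\Omega$ acts on slopes as an isometry does, so the number of these choices is bounded by an absolute constant. The arc $e_i$ is the core of the rational tangle. It remains to choose an order and orientations for at most $m$ arcs.
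\end{proof}

\section{Outline of the Count}
\label{outlinesect}

Lemma~\ref{undolem} is useful when a knot has many inequivalent markings by chords. We will only use the following chords.

Let $D$ be a knot diagram. At each crossing choose a chord that cuts off one corner. In each region with $k \geq 4$ corners choose $k-3$ further chords that triangulate the region, where the edges of $D$ play the role of vertices and the corners play the role of sides. Make all of these chords disjoint and orient them. Let $\mathcal{C}(D)$ be the set of nontrivial cords that they represent.

Many chords may represent the same cord. The first lemma says that this can be extreme for only a few knots.

\begin{Lem}
\label{fewlem}
There is an absolute constant $C_2$ such that, for $n \geq 3$ and $J \geq 1$, at most $n^{C_2J^6}$ prime knots have a diagram $D$ with at most $n$ crossings and $|\mathcal{C}(D)| \leq J$.
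\end{Lem}

Distinct cords may still be equivalent under $\Gamma$, which is often infinite. The second lemma says that a bounded number of marks breaks most of this symmetry.

\begin{Lem}
\label{symlem}
For each $\tau$ there are constants $m$ and $I$ with the following property. Let $K$ be a prime knot with at most $\tau$ pieces and let $\mathcal{C}$ be a nonempty finite set of nontrivial cords. Then for some $k \leq m$ there are at least $(\sqrt{|\mathcal{C}|} - m)/I$ ordered $k$-tuples of distinct elements of $\mathcal{C}$, no two of which are equivalent under $\Gamma$.
\end{Lem}

Lemma~\ref{fewlem} is proved in Sections~\ref{treesect} and~\ref{fewsect}, and Lemma~\ref{symlem} in Section~\ref{symsect}.

\section{Proof of the Main Theorem}
\label{mainsect}

We need two known counts. By Welsh~\cite{welsh}, building on Ernst and Sumners~\cite{es},
$$2.68 \leq \liminf P(n)^{1/n} \leq \limsup P(n)^{1/n} < \infty.$$
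By~\cite{es}, there are $O(2^n)$ two-bridge knots with at most $n$ crossings.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We may assume that $n$ is large. For each knot $K$ counted by $P_\tau(n)$, fix a diagram $D$ with at most $n$ crossings. Discard the two-bridge knots and the knots with $|\mathcal{C}(D)| \leq n^{1/7}$. By Lemma~\ref{fewlem} we have discarded at most
$$O(2^n) + \exp(C_2 n^{6/7} \log n) \leq P(n)/n$$
knots.

For each remaining knot, apply Lemma~\ref{symlem} to $\mathcal{C}(D)$ and represent each cord by one of the chosen chords. This gives at least $(n^{1/14} - m)/I$ distinct marked knots. By Lemma~\ref{primelem}, each of them yields a prime knot with at most $n + c$ crossings, where $c = c_0m$. By Lemma~\ref{undolem}, no knot is produced more than $C_1$ times. Therefore
$$\left(P_\tau(n) - \frac{P(n)}{n}\right) \frac{n^{1/14} - m}{I} \leq C_1 P(n+c),$$
which proves the first statement.

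Since $P$ is nondecreasing and grows at most exponentially,
$$\sum_{n=3}^N \log \frac{P(n+c)}{P(n)} \leq c \log P(N+c) = O(N),$$
and every term is nonnegative. So $P(n+c) > n^{1/28}P(n)$ holds for only $O(N/\log N)$ of the integers $n$ between $\sqrt{N}$ and $N$. The second statement follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincoro}]
It suffices to bound the number of pieces in each class. A hyperbolic knot has one piece. The JSJ tori of a bundle are swept out by the canonical reducing curves of its monodromy, so a knot in class (3) has at most $g+1$ pieces.

For class (2), the rank is at most the Heegaard genus. Weidmann~\cite{weid} proved that if a noncyclic, freely indecomposable group of rank $r$ acts minimally on a tree, and no nontrivial element fixes a path of three edges, then there are at most $4r-3$ orbits of vertices. By Lemma~\ref{acyllem} below, this applies to the JSJ splitting of $G$.
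\end{proof}

\section{The Tree of Pieces}
\label{treesect}

From now on $K$ is prime. A Seifert fibered piece of a knot is a torus knot exterior, a cable space, or the product of a circle and a planar surface. The last kind contains $\partial X$ only when $K$ is composite; see~\cite{bud}. In each case the regular fiber generates the center of the fundamental group of the piece. The fibers of adjacent Seifert pieces are not parallel.

Let $\mathcal{T}$ be the tree with a vertex for each lift of a piece to the universal cover of $X$, and an edge for each lift of a JSJ torus. For each lift of $\partial X$ add one more edge, ending in a leaf. We call the leaves \textit{cusps} and identify them with the cosets $x\Pi$. A cord is then a $G$-orbit of ordered pairs of cusps.

Let $v$ be a vertex that is not a leaf, with stabilizer $G_v$. If $v$ is hyperbolic then $G_v$ is a Kleinian group. If $v$ is Seifert then $G_v$ modulo the fiber is a Fuchsian group, and we choose it to have finite area. In both cases we identify the edges at $v$ with the parabolic fixed points. The stabilizer of an edge then acts by parabolic maps.

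\begin{Lem}
\label{acyllem}
A nontrivial element of $G$ that fixes two edges at a vertex $v$ is a power of the fiber of a Seifert piece at $v$. No nontrivial element fixes a path of three edges.
\end{Lem}

\begin{proof}
A parabolic map has a single fixed point, which gives the first statement. An element fixing three consecutive edges would be a power of the fibers of two adjacent pieces.
\end{proof}

For $x \in G$ let $Z(x) = \Pi \cap x\Pi x^{-1}$. By Lemma~\ref{acyllem} there are three possibilities. If $x \in \Pi$ then $Z(x) = \Pi$. If the piece containing $\partial X$ is Seifert fibered with fiber $h$, and $x \notin \Pi$ lies in the group of this piece, then $Z(x) = \langle h \rangle$. Otherwise $Z(x)$ is trivial. In every case $x$ commutes with $Z(x)$.

\begin{Lem}
\label{trianglelem}
Given three cords, at most two $G$-orbits of ordered triples of cusps have these cords as their sides.
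\end{Lem}

\begin{proof}
If a side is trivial then two of the cusps coincide, and another side determines the orbit. Otherwise fix the first two cusps $w_1, w_2$, and let $w$ and $w'$ be two possibilities for the third. There are elements $g_1$ and $g_2$, fixing $w_1$ and $w_2$ respectively, such that $g_1w = g_2w = w'$. The two tripods in $\mathcal{T}$ have the same side lengths, so they have the same center $v$. Hence $g_i$ fixes the path from $w_i$ to $v$.

Let $a_1, a_2, d, d'$ be the edges at $v$ that lead toward $w_1, w_2, w, w'$. Normalize so that $a_1 = \infty$ and $a_2 = 0$. Then $g_1$ acts as $z \mapsto z + s_1$, and $g_2$ acts as $z \mapsto z/(1+s_2z)$. Their derivatives at $d$ are $1$ and $(d'/d)^2$. The element $g_1^{-1}g_2$ fixes $d$, so its derivative there is $1$. We conclude that $d' = \pm d$.

It remains to show that the triples are equivalent when $d' = d$. In this case $g_i$ fixes the path from $w_i$ to $v$ as well as the edge $d$. If either $g_i$ is trivial then $w' = w$. Otherwise Lemma~\ref{acyllem} shows that $w_1$ and $w_2$ are both adjacent to $v$ and that $g_1$ is a power of the fiber at $v$. Then $g_1$ fixes $w_2$, so it carries one triple to the other.
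\end{proof}

We will use this in algebraic form, and we write $\Pi$ additively when convenient. Fix $x,y,z \in G$ and consider the solutions $(o_1,o_2,o_3) \in \Pi^3$ of
\begin{equation}
\label{releqn}
x\, o_1\, y\, o_2\, z\, o_3 = 1.
\end{equation}
Let $S \subset \Pi^3$ be the subgroup generated by the \textit{slides}
$$(u,0,-u),\ u \in Z(x); \quad (-u,u,0),\ u \in Z(y); \quad (0,-u,u),\ u \in Z(z).$$
Adding a slide to a solution gives another solution.

\begin{Lem}
\label{cosetlem}
The solutions of (\ref{releqn}) form at most two cosets of $S$.
\end{Lem}

\begin{proof}
A solution gives the triple of cusps $(x^{-1}\Pi, \Pi, o_1y\Pi)$, whose sides are the cords of $x$, $y$ and $z$. Suppose that $g \in G$ carries the triple of a solution $o$ to that of a solution $o'$. Then $g \in Z(x)$ and $g + o_1 - o_1' \in Z(y)$. After adding slides of the first two kinds we may assume that $o_1 = o_1'$. Then $o_2zo_3 = o_2'zo_3'$, so $o$ and $o'$ differ by a slide of the third kind. Now apply Lemma~\ref{trianglelem}.
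\end{proof}

\section{Diagrams with Few Cords}
\label{fewsect}

Orient $S^3$ and $K$, and identify $\Pi$ with $\Z^2$ using the meridian $\mu$ and the longitude $\lambda$. For $x \in G$ let $\|x\|$ be the least number of conjugates of $\mu^{\pm 1}$ whose product is $x$. This function is subadditive and is unchanged by inversion and conjugation.

\begin{Lem}
\label{normlem}
If $p = \mu^a\lambda^b$ then $|a| \leq \|p\|$ and $|b| \leq 4\|p\|$.
\end{Lem}

\begin{proof}
The first bound follows by abelianizing. Thus $\lambda^b$ is a product of at most $2\|p\|$ conjugates of $\mu^{\pm 1}$, with total exponent zero. Each factor is a commutator times $\mu^{\pm 1}$, so $\lambda^b$ is a product of at most $2\|p\|$ commutators. It therefore bounds a singular surface in $X$ of genus at most $2\|p\|$, which represents $b$ times the class of a Seifert surface. Gabai~\cite[Corollary 6.18]{gab} proved that singular surfaces give the same Thurston norm as embedded ones. The Seifert class of a nontrivial knot has norm at least one, so $|b| \leq 4\|p\|$.
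\end{proof}

\begin{proof}[Proof of Lemma~\ref{fewlem}]
Let $D$ be a diagram of $K$ with at most $n$ crossings and $|\mathcal{C}(D)| \leq J$. We will record a small amount of data and show that it determines $K$. All implied constants are absolute.

The exterior $X$ is built from $\partial X$ by attaching a vertical arc at each crossing, a disk for each region, and two 3-cells. Up to orientation, a vertical arc has the same cord as the chord at its crossing. Cut the disks along the other chosen chords. Each 2-cell now has at most three arcs in its boundary.

Join the endpoints of the arcs to a base point by paths in $\partial X$ that follow the diagram less than once around $K$. Each oriented arc $e$ then defines an element $x_e \in G$. The group $G$ is generated by $\Pi$ and the $x_e$, subject to $O(n)$ relations of the form
\begin{equation}
\label{preseqn}
x_e\, q_1\, x_f\, q_2\, x_g\, q_3 = 1, \qquad q_1,q_2,q_3 \in \Pi.
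\end{equation}
Here we allow a formal arc whose element is $1$. This puts the monogons, the bigons and the relations $x_ex_{\bar e} = 1$ into the same form. All of these loops cross the diagram $O(n)$ times, so $\|x_e\|$ and $\|q_i\|$ are $O(n)$.

The oriented arcs represent at most $2J$ nontrivial cords. Choose representatives $y_1, y_2, \dots$ for them among the $x_e$, and let $y_0 = 1$. If $e$ has the cord of $y_i$ then $x_e = ay_ib$ for some $a,b \in \Pi$, so we can write
$$x_e = c_e\,(y_i\, r_e)\,c_e^{-1}, \qquad c_e, r_e \in \Pi.$$
For the formal arc take $r_e = 0$. We have no bound on $c_e$. However, $\|r_e\| \leq \|x_e\| + \|y_i\|$, so by Lemma~\ref{normlem} the coordinates of $r_e$, and those of the $q_i$, are $O(n)$.

After this substitution, a relation $\rho$ of the form (\ref{preseqn}) says that
\begin{multline*}
u_\rho(c) = (\,r_e + q_1 + c_f - c_e,\ \ r_f + q_2 + c_g - c_f,\ \ r_g + q_3 + c_e - c_g\,)
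\end{multline*}
is a solution of $y_io_1y_ko_2y_lo_3 = 1$, where $y_i, y_k, y_l$ represent the cords of $e,f,g$. The \textit{type} $\theta(\rho)$ is the triple $(i,k,l)$ together with the coset of the slide group that contains this solution. Write $S_\theta$ for the slide group of a type $\theta$. By Lemma~\ref{cosetlem}, the number $\Theta$ of types that occur is at most $2(2J+1)^3$. Choose a solution $o^\theta$ of each type. Together these form a vector $o(K) \in (\Z^2)^{3\Theta}$.

Let $L \subset (\Z^2)^{3\Theta}$ be the set of all vectors $(\hat o^\theta)$ for which there exist elements $\hat c_e \in \Z^2$ with
\begin{equation}
\label{syseqn}
u_\rho(\hat c) \in \hat o^{\theta(\rho)} + S_{\theta(\rho)} \qquad \text{for every } \rho.
\end{equation}
By construction, $o(K) \in L$. The \textit{data} of $K$ consist of the list of subgroups $Z(y_i) \subset \Z^2$, the list of triples $(i,k,l)$ belonging to the types, and the set $L$. The vector $o(K)$, which may be very large, is not part of the data.

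\begin{Claim}
\label{dataclaim}
There are at most $n^{O(J^6)}$ possibilities for the data.
\end{Claim}

\begin{proof}
If the piece containing $\partial X$ is Seifert fibered, then $K$ is a $(p,q)$-cable, with $q \geq 2$, of a possibly trivial knot $K_0$, and $h = \mu^{pq}\lambda$. Schubert's formula~\cite{schu} for the Seifert genus is
$$2g(K) = 2q\,g(K_0) + (|p|-1)(q-1).$$
Since $2g(K) \leq n$, we have $|pq| \leq (n+1)^2$. It follows that the two lists have $n^{O(J^6)}$ possibilities.

Use the basis $(\mu,h)$ of $\Pi$ in the Seifert case, and the basis $(\mu,\lambda)$ otherwise. Each $Z(y_i)$ is spanned by a subset of the basis, so the system (\ref{syseqn}) splits into one system for each coordinate. Fix a coordinate, and call an arc \textit{free} if its group $Z(y_i)$ contains that basis vector. The three entries of $u_\rho$ sit at the three corners of a triangle. Divide the corners into classes by merging the two ends of each free side. The condition for $\rho$ says that $u_\rho(\hat c) - \hat o^{\theta(\rho)}$ sums to zero over each class.

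These sums telescope. So each equation has the form
$$\hat c_f - \hat c_e = (\text{a sum of at most three entries of } \hat o) + (\text{an integer of size } O(n^3)),$$
where possibly $e = f$. View the $O(n)$ equations as the edges of a graph whose vertices are the arcs. The system has an integer solution $\hat c$ exactly when the right hand sides sum to zero, with signs, around every embedded cycle of this graph. Each cycle thus gives an affine equation in the $3\Theta$ entries of $\hat o$, with integer coefficients of size $O(n^4)$.

The equations are consistent because $L$ is not empty, so at most $3\Theta$ of them imply the rest. Hence there are at most $n^{O(\Theta^2)}$ possibilities for $L$, and $\Theta^2 = O(J^6)$.
\end{proof}

\begin{Claim}
\label{hopfclaim}
Two knots with the same data are equivalent.
\end{Claim}

\begin{proof}
Let $\tilde K$ have the same data as $K$, with group $\tilde G$ and representatives $\tilde y_i$. Then $o(\tilde K)$ lies in $L$, so (\ref{syseqn}) has a solution $\hat c$ with $\hat o = o(\tilde K)$. Define $\phi : G \to \tilde G$ to be the identity on $\Z^2$ and set
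$$\phi(x_e) = \hat c_e\,(\tilde y_i\, r_e)\,\hat c_e^{-1}$$
whenever $e$ has the cord of $y_i$. The two knots have the same slide groups. So (\ref{syseqn}) says that $u_\rho(\hat c)$ solves the corresponding equation in $\tilde G$, which means that $\phi$ respects every relation (\ref{preseqn}). The image of $\phi$ contains the peripheral subgroup and every $\tilde y_i$, so $\phi$ is onto.

By symmetry there is also an epimorphism $\tilde G \to G$. Knot groups are residually finite~\cite{hemp} and therefore Hopfian, so $\phi$ is an isomorphism. It preserves the meridian and the longitude, so the knots are equivalent by Waldhausen's theorem~\cite{wald}.
\end{proof}

Claims~\ref{dataclaim} and~\ref{hopfclaim} together prove the lemma.
\end{proof}

\section{Symmetries}
\label{symsect}

Assume that $K$ has at most $\tau$ pieces. Each element of $\Gamma$ can be isotoped to preserve the union of the JSJ tori. Let $\Gamma_0 \subset \Gamma$ consist of the elements that preserve each piece and act trivially on the fundamental group of each JSJ torus and of $\partial X$. There are at most $\tau$ of these tori. Each has a meridian and a longitude, determined up to sign by its position in $S^3$. Hence $\Gamma_0$ has index at most $I = \tau!\,4^\tau$.

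A \textit{segment} is a $G$-orbit of ordered pairs of distinct edges at a common vertex of $\mathcal{T}$. Equivalently, it is a homotopy class of essential paths in a piece, with endpoints in the boundary of that piece. The path in $\mathcal{T}$ between the two cusps of a nontrivial cord determines a finite sequence of segments, which we call the \textit{itinerary} of the cord. An element of $\Gamma_0$ that fixes a cord fixes each term of its itinerary.

\begin{proof}[Proof of Lemma~\ref{symlem}]
We first control the segments, and then the way they are joined.

\begin{Claim}
\label{segclaim}
There is a number $m_0$, depending only on $\tau$, with the following property. Every finite set $A$ of segments in a piece $Y$ has a subset $A_0$, of size at most $m_0$, such that an element of $\Gamma_0$ that fixes each member of $A_0$ fixes each member of $A$.
\end{Claim}

\begin{proof}
Let $\gamma \in \Gamma_0$. If $Y$ is hyperbolic then $\gamma$ acts on the segments of $Y$ as an isometry does. If $\gamma$ fixes one segment, then a lift of this isometry fixes two parabolic points and commutes with the stabilizer of one of them. Such a lift is the identity, so a single segment suffices for $A_0$.

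If $Y$ is Seifert fibered, regard its base as a sphere with punctures and cone points. Segments correspond to homotopy classes of essential arcs between punctures in the base orbifold. The element $\gamma$ induces an orientation preserving mapping class of the base that fixes each puncture. It also fixes the cone points, since their orders are distinct. For a torus knot exterior or a cable space there are only three special points, so this mapping class is trivial.

In the remaining case the base is a sphere with at most $\tau$ punctures and no cone points. Represent segments by geodesic arcs. For $A_0 \subset A$, let $F(A_0)$ be a regular neighborhood of the arcs of $A_0$ and of all the punctures, together with all complementary disks. A strictly increasing chain of such subsurfaces has length bounded in terms of $\tau$. Adding one arc at a time, we find a set $A_0$ of bounded size such that every arc of $A$ is homotopic into $F(A_0)$.

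Suppose that $\gamma$ fixes each member of $A_0$. Then it preserves each component of $F(A_0)$. By the Nielsen--Thurston classification~\cite{fm}, some power of $\gamma$ is supported in the complement of $F(A_0)$. So $\gamma$ has finite order on each component, when the boundary curves are treated as punctures. It fixes all of these punctures, since different boundary curves of a component cut off different sets of the original punctures. A component that contains an essential arc is a sphere with at least three punctures, so $\gamma$ is trivial on it. Therefore $\gamma$ fixes each member of $A$.
\end{proof}

\begin{Claim}
\label{transclaim}
If $\gamma \in \Gamma_0$ fixes a nontrivial cord then it fixes every cord with the same itinerary.
\end{Claim}

\begin{proof}
Choose a base point in each torus, and arrange that $\gamma$ fixes these points. Represent the segments of the itinerary by paths $s_1,\dots,s_\ell$ between base points, where $s_i$ runs from the torus $T_{i-1}$ to the torus $T_i$ and $T_0 = T_\ell = \partial X$. Every cord with this itinerary is represented by a path
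$$s_1\,p_1\,s_2\,p_2 \cdots p_{\ell-1}\,s_\ell, \qquad p_i \in \pi_1(T_i).$$

By the normal form theorem for graphs of groups, two tuples $(p_i)$ and $(p_i')$ give the same cord exactly when there are $a_i \in \pi_1(T_{i-1})$ and $b_i \in \pi_1(T_i)$ with $a_is_i = s_ib_i$ and $p_i' - p_i = a_{i+1} - b_i$. The differences allowed by this condition form a subgroup. So the cords with this itinerary are identified with a quotient of the abelian group $\bigoplus \pi_1(T_i)$.

The element $\gamma$ fixes each segment, so it changes $s_i$ only by loops in the tori at its two ends. It also acts trivially on each $\pi_1(T_i)$. Hence it acts on the quotient group by a translation, and a translation with a fixed point is the identity.
\end{proof}

Apply Claim~\ref{segclaim}, in each piece, to the segments that occur in the itineraries of $\mathcal{C}$. For each segment it selects, choose a cord of $\mathcal{C}$ whose itinerary contains that segment. This gives a set $\mathcal{M} \subset \mathcal{C}$ of at most $\tau m_0$ cords. An element of $\Gamma_0$ that fixes each member of $\mathcal{M}$ fixes the itinerary of every cord in $\mathcal{C}$.

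Either $\mathcal{C}$ contains at least $\sqrt{|\mathcal{C}|}$ cords with pairwise distinct itineraries, or it contains at least $\sqrt{|\mathcal{C}|}$ cords with the same itinerary. Call this collection $\mathcal{C}'$. In the second case, add one member of $\mathcal{C}'$ to $\mathcal{M}$ and apply Claim~\ref{transclaim}. In both cases, no element of $\Gamma_0$ that fixes each member of $\mathcal{M}$ sends one member of $\mathcal{C}'$ to another.

Order $\mathcal{M}$ and append each element of $\mathcal{C}' \setminus \mathcal{M}$ in turn. With $m = \tau m_0 + 2$, this gives at least $\sqrt{|\mathcal{C}|} - m$ tuples of a common length at most $m$, no two of which are equivalent under $\Gamma_0$. Each orbit of $\Gamma$ is a union of at most $I$ orbits of $\Gamma_0$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adams}
C.~Adams.
\newblock {\em The Knot Book}.
\newblock W. H. Freeman, 1994.

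\bibitem{al}
I.~Agol and Y.~Liu.
\newblock Presentation length and Simon's conjecture.
\newblock {\em J. Amer. Math. Soc.}, 25:151--187, 2012.

\bibitem{bm}
Y.~Belousov and A.~Malyutin.
\newblock Hyperbolic knots are not generic.
\newblock arXiv:1908.06187.

\bibitem{bs}
F.~Bonahon and L.~Siebenmann.
\newblock The characteristic toric splitting of irreducible compact 3-orbifolds.
\newblock {\em Math. Ann.}, 278:441--479, 1987.

\bibitem{bud}
R.~Budney.
\newblock JSJ-decompositions of knot and link complements in $S^3$.
\newblock {\em Enseign. Math.}, 52:319--359, 2006.

\bibitem{chap}
H.~Chapman.
\newblock Asymptotic laws for random knot diagrams.
\newblock {\em J. Phys. A}, 50:225001, 2017.

\bibitem{dp}
T.~Delzant and L.~Potyagailo.
\newblock Volumes of hyperbolic 3-manifolds and presentations of their fundamental groups.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 154:279--286, 2013.

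\bibitem{dt}
N.~Dunfield and D.~Thurston.
\newblock A random tunnel number one 3-manifold does not fiber over the circle.
\newblock {\em Geom. Topol.}, 10:2431--2499, 2006.

\bibitem{es}
C.~Ernst and D.~W. Sumners.
\newblock The growth of the number of prime knots.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 102:303--315, 1987.

\bibitem{fm}
B.~Farb and D.~Margalit.
\newblock {\em A Primer on Mapping Class Groups}.
\newblock Princeton University Press, 2012.

\bibitem{gab}
D.~Gabai.
\newblock Foliations and the topology of 3-manifolds.
\newblock {\em J. Differential Geom.}, 18:445--503, 1983.

\bibitem{hemp}
J.~Hempel.
\newblock Residual finiteness for 3-manifolds.
\newblock In {\em Combinatorial Group Theory and Topology}, Ann. of Math. Stud. 111, pages 379--396, 1987.

\bibitem{john}
J.~Johnson.
\newblock Surface bundles with genus two Heegaard splittings.
\newblock {\em J. Topol.}, 1:671--692, 2008.

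\bibitem{mal}
A.~Malyutin.
\newblock On the question of genericity of hyperbolic knots.
\newblock {\em Int. Math. Res. Not.}, 2020(21):7792--7828.

\bibitem{schu}
H.~Schubert.
\newblock Knoten und Vollringe.
\newblock {\em Acta Math.}, 90:131--286, 1953.

\bibitem{wald}
F.~Waldhausen.
\newblock On irreducible 3-manifolds which are sufficiently large.
\newblock {\em Ann. of Math.}, 87:56--88, 1968.

\bibitem{weid}
R.~Weidmann.
\newblock The Nielsen method for groups acting on trees.
\newblock {\em Proc. London Math. Soc.}, 85:93--118, 2002.

\bibitem{welsh}
D.~J.~A. Welsh.
\newblock On the number of knots and links.
\newblock In {\em Sets, Graphs and Numbers}, Colloq. Math. Soc. J\'anos Bolyai 60, pages 713--718, 1992.

\end{thebibliography}

\end{document}
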